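\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\bS{\mathbb S}
\def\E{\mathbf E}\def\bP{\mathbf P}\def\be{\mathbf e}\def\1{\mathbf 1}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cG{\mathcal G}\def\cR{\mathcal R}\def\cU{\mathcal U}
\def\eps{\varepsilon}\def\p{\partial}\def\fz{\mathfrak z}
\def\nn#1{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Large $N$ limit of the continuum $O(N)$ nonlinear sigma model in two dimensions}
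\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $O(N)$ nonlinear sigma model on $\T^2$, regularized by a lattice and renormalized by fixing a physical mass. We prove that its components converge to independent massive Gaussian free fields as $N$ and the inverse lattice spacing tend to infinity at arbitrary relative rates. Thus the large $N$ limit of this asymptotically free theory commutes with the continuum limit. With the same uniformity we identify the interaction at order $1/N$, which is the chain of bubbles at infinite coupling. The proof is a renormalization group whose fluctuation integrals are performed by stochastic quantization, with estimates that do not depend on $N$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\T^2=\R^2/\Z^2$. For a power of two $M$, let $\Lambda_M$ be the set of square cells of side $1/M$, regarded as the graph $(\Z/M\Z)^2$. Let $\bS$ be the unit sphere of $\R^N$, with uniform probability $dS$. The subject of this paper is the probability measure
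\begin{equation}\label{e:nu}
d\nu_{N,M,\beta}(S)\propto\exp\Big(-\frac{N\beta}{2}\sum_{x\sim y}|S_x-S_y|^2\Big)\prod_{x\in\Lambda_M}dS_x ,
\end{equation}
the lattice regularization of the $O(N)$ nonlinear sigma model.

This model is the infinite coupling version of the linear sigma model, whose large $N$ limit on $\T^2$ was obtained through stochastic quantization by Shen, Smith, Zhu and Zhu \cite{SSZZ}. The linear model is superrenormalizable, and Wick ordering removes its cutoff. The nonlinear model is critical. Every scale contributes to the renormalization of both the coupling and the field, and $\beta$ must diverge with $M$. Its solution at $N=\infty$, a free field with a dynamically generated mass, is the standard example of dimensional transmutation. That solution is derived by letting $N\to\infty$ \emph{before} removing the cutoff. We ask whether it also describes the continuum theory, in which the cutoff is removed first.

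We view $S$ as a piecewise constant function on $\T^2$ and write
\[
S(f)=\int_{\T^2}fS,\qquad G(k)=\E|S(\phi_k)|^2,\qquad \phi_k(x)=e^{2\pi ik\cdot x}.
\]
Fix $m>0$. We renormalize by the second moment mass and the susceptibility. That is, $\beta_{N,M}$ is the largest $\beta$ for which
\begin{equation}\label{e:ren}
\frac{G((1,0))}{G(0)}=\frac{m^2}{m^2+4\pi^2},
\qquad\text{and at this $\beta$ we set}\qquad
\Phi=\Big(\frac{N}{m^2G(0)}\Big)^{1/2}S .
\end{equation}
Let $\cC=(m^2-\Delta)^{-1}$, and let $\nu=\mathcal N(0,\cC)$ be the Gaussian free field on $\T^2$. The conditions \eqref{e:ren} fix two numbers. Our first result says that for large $N$ they determine the whole law, whatever the cutoff.

\begin{theorem}[Large $N$ limit, uniformly in the cutoff]\label{th:1}
The number $\beta_{N,M}$ exists when $\min(N,M)$ is large. As $\min(N,M)\to\infty$:
\begin{itemize}
\item for all $k\ge1$ and $s>1$, the law of $(\Phi_1,\dots,\Phi_k)$ converges weakly on $H^{-s}(\T^2)^k$ to $\nu^{\otimes k}$;
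\item $\beta_{N,M}/\log M\to 1/(2\pi)$.
\end{itemize}
\end{theorem}

The interaction is seen in the $O(N)$ invariant observables $X(f,g)=N^{-1}\Phi(f)\cdot\Phi(g)$. Write $\cC(f,g)=\int f\,\cC g$, and let $\widehat{\cC^2}(k)=\sum_{l\in\Z^2}\widehat\cC(l)\widehat\cC(k-l)$ be the bubble.

\begin{theorem}[The interaction at order $1/N$]\label{th:2}
Let $f,g$ be real trigonometric polynomials, and put $w=(\cC f)(\cC g)$. As $\min(N,M)\to\infty$, the variable $\sqrt N\,(X(f,g)-\E X(f,g))$ converges in law to a centered Gaussian with variance
\begin{equation}\label{e:Sigma}
\Sigma(f,g)=\cC(f,f)\,\cC(g,g)+\cC(f,g)^2-2\sum_{k\in\Z^2}\frac{|\widehat w(k)|^2}{\widehat{\cC^2}(k)} ,
\end{equation}
and $N\Var X(f,g)\to\Sigma(f,g)$.
\end{theorem}

The first two terms of \eqref{e:Sigma} are those of $N$ free fields. The last is the exchange of the Lagrange multiplier, with propagator $1/(2\widehat{\cC^2})$. It is the infinite coupling form of the bubble chain found for the linear model in \cite{Kup2,SSZZ}. Since no relation between $N$ and $M$ is required, we may let $M\to\infty$ first.

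\begin{corollary}[Continuum limits]\label{cor}
For each large $N$, the laws of $\Phi$ are tight as $M\to\infty$. Let $\nu^N$ be any limit point. Then the first $k$ components of $\nu^N$ converge to $\nu^{\otimes k}$ as $N\to\infty$, and $\nu^N$ is not Gaussian when $N$ is large.
\end{corollary}

We work in a fixed physical volume, as in \cite{SSZZ}. We do not prove that $\nu^N$ is unique, we do not take the infinite volume limit, and we give no rate of convergence.

The proof reduces \eqref{e:nu}, by block spin transformations, to a model on a lattice $\Lambda_n$ whose size does not depend on $N$ or $M$. There the limit $N\to\infty$ is a finite dimensional Laplace problem. The reduction takes an unbounded number of steps and must be uniform in $N$. Three observations make it possible.

First, for large $N$ rough configurations can be discarded at all scales at once. The effective inverse coupling on $\Lambda_n$ is at least $c\log n$, so a large gradient has probability $n^{-cN}$, which beats the number of sites. To prove this we need the effective action only on smooth configurations. The reason is that our effective measures lie \emph{below} the true law of the block spins, and so have mass at most one.

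Second, the interaction in each block is of order $N$, so it cannot be expanded uniformly in $N$. We represent the fluctuation field instead as the stationary solution of its Langevin equation, and differentiate that solution pathwise in the background. The resulting bounds are in operator norms on $\R^N$ and do not see the dimension.

Third, the effective action on the last lattice is not explicit. As a function of the Gram matrix of the spins, however, its nonlinear part is dominated by the entropy. This forces a unique saddle point, which is that of a free field.

\subsection{Background and earlier work}

The large $N$ limit of spin models goes back to Stanley \cite{St}. Asymptotic freedom of \eqref{e:nu} was discovered by Polyakov \cite{Po}. See \cite{CR} for the formal $1/N$ expansion in two dimensions, including its finite size scaling form.

Kupiainen \cite{Kup1} proved that the $1/N$ expansion of the lattice model is asymptotic at fixed $\beta$, with a mass gap for $N\ge N_0(\beta)$. Related results with a fixed cutoff are in \cite{Ko,IT}. For the continuum linear model see \cite{Kup2,SSZZ}. Delgadino and Smith \cite{DS} recently proved convergence of the linear model to the free field in infinite volume at every coupling $\lambda$. They approach the nonlinear model by letting $\lambda\to\infty$, under the condition $\lambda(\log\lambda)^2=o(\log N)$. In all these works $N$ must be large compared with the scale separation. Limits of local lattice observables are studied in \cite{AK}, and uniformly in the volume for $d\ge3$ in \cite{JHL}.

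Whether the expansion survives the continuum limit has been disputed. Patrascioiu and Seiler \cite{PS1} pointed out that it is not uniform in $\beta$ for quantities such as the correlation length in lattice units. Campostrini and Rossi answered that dimensionless ratios of physical quantities behave uniformly. The reply \cite{PS2} objected that this is a claim about the truncation error, which is not controlled by computing terms. Theorems \ref{th:1} and \ref{th:2} control that error on the torus, for the leading term and for the $1/N$ interaction.

At fixed $N$, the hierarchical continuum model was constructed in \cite{GK2}. In 2026 exponential decay was proved for all $N\ge3$ and all temperatures \cite{OAI1,DHY}, and a massive continuum limit on the plane was constructed for $N=3$ \cite{OAI2}. These results do not address the limit $N\to\infty$, and we do not use them.

We borrow several ideas. The Gaussian block spin operators, and the expansion around a background field, are those of Gaw\k edzki--Kupiainen \cite{GK1} and Ba\l aban \cite{Ba}; see also \cite{DST}. Estimating a convex model through its Langevin dynamics follows Helffer--Sj\"ostrand \cite{HS} and Naddaf--Spencer \cite{NS}. The second variation in Section \ref{s:large} is a lattice form of the stability inequality for harmonic maps into spheres \cite{SU}. The rotation used to compute the flow is Polyakov's \cite{Po}.

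\subsection{Structure of the paper}

Section \ref{s:eff} defines the class of effective actions, and Section \ref{s:large} excludes large gradients. Section \ref{s:step} performs one renormalization step, which is iterated in Section \ref{s:iter}. Section \ref{s:last} treats the last lattice and proves the main results. Appendix \ref{s:app} contains the Gaussian estimates.

\section{Effective actions}\label{s:eff}

On $\Lambda=\Lambda_n$, with $n$ a power of two, $|x-y|$ is the graph distance. For $Y\in(\R^N)^\Lambda$ we write $(\cdot,\cdot)$ and $\|\cdot\|$ for the unweighted $\ell^2$ product and norm, and
\[
\|\nabla Y\|^2=\sum_{x\sim y}|Y_x-Y_y|^2,\qquad \overline Y_x=Y_x/|Y_x| .
\]
A unit vector $\be$ also denotes the corresponding constant configuration, and $\Pi_\be$ is the projection onto $\be^\perp$. The smooth configurations are
\[
\cG(s)=\{S\in\bS^\Lambda:\ |S_x-S_y|<s\text{ for all }x\sim y\}.
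\]
A function $F$ on $\cG(s)$ is always extended by $F(Y)=F(\overline Y)$. Its derivative $D_{x_1\dots x_k}F$ is a multilinear map on $\R^N$, and $|D_{x_1\dots x_k}F|$ is the operator norm. Throughout, $N\ge12$.

The parameters are chosen in the following order:
\begin{enumerate}
\item absolute constants $\kappa,a,A_1,\dots,A_4$;
\item a large power of two $K$;
\item a small $\eps>0$;
\item large numbers $\rho_*$, $n_0$, $N_1$.
\end{enumerate}
Constants $C,c$ depend only on (1), and constants $B$ only on $\kappa,a,A_1$. Constants $C_K$ may also depend on $K$, and $C_\eps,c_\eps$ on $K$ and $\eps$.

\begin{definition}\label{d:adm}
A pair $(h,O)$ of maps on $\cG(\eps)\subset\bS^{\Lambda_n}$ is \emph{admissible} if $h(S)=\frac12(S,QS)+W(S)$ and the following hold.
\begin{itemize}
\item[(Q)] $Q$ is the periodization of a given kernel on $\Z^2$ that has zero sum and the symmetries of the square. With $p_n=(2\pi/n,0)$,
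\[
|Q(x)|\le A_1e^{-\kappa|x|},\qquad \widehat Q(p)\ge a|p|^2\ \text{ on }[-\pi,\pi]^2,\qquad \widehat Q(p_n)=|p_n|^2 .
\]
\item[(W)] $W$ is $C^4$ and invariant under $O(N)$ and the lattice symmetries. It vanishes at constant configurations together with its first three derivatives, and
\[
|D_{x_1\dots x_4}W|\le A_2e^{-\kappa\diam(x_1,\dots,x_4)} .
\]
\item[(O)] $O:\cG(\eps)\to(\R^N)^{\Lambda}$ is $C^2$ and equivariant under the same symmetries. Moreover $O(\be)=\be$, $|O_x|\le2$, and
\[
|D_yO_x|\le A_3e^{-\kappa|x-y|},\qquad |D_{yz}O_x|\le A_4e^{-\kappa\diam(x,y,z)} .
\]
\end{itemize}
\end{definition}

The map $O$ will represent the microscopic spin at a coarser scale. By (Q), $\widehat Q(p)=\alpha|p|^2+O(|p|^4)$ with $\alpha=1+O(n^{-2})$. For antisymmetric $\Omega$, symmetry and homogeneity give the Ward identities
\begin{equation}\label{e:ward}
\sum_yD_yh[\Omega Y_y]=0,\qquad \sum_yD_yO_x[\Omega Y_y]=\Omega O_x,\qquad D_yh[Y_y]=0,\qquad D_yO_x[Y_y]=0 .
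\end{equation}
The identities for $h$ also hold for $W$. By equivariance, $D_yO_x(\be)=o_{xy}\Pi_\be$ with scalars $o_{xy}$, and $\sum_yo_{xy}=1$.

Lower order derivatives will be estimated by integrating along the following path.

\begin{lemma}\label{l:path}
There is an absolute constant $C_0$ with the following property. Let $s\le1/C_0$, $S\in\cG(s)$ and $x\in\Lambda$. Then there is a piecewise smooth path $(S^t)_{t\in[0,1]}$ in $\cG(C_0s)$ from the constant configuration $S_x$ to $S$, with $|\p_tS^t_y|\le C_0s|y-x|$.
\end{lemma}

\begin{proof}
Let $l$ be a power of two with $\delta/(2s)<l\le\delta/s$, where $\delta$ is a small absolute constant. If $n\le4l$, put $w\equiv S_x$.

Otherwise let $\varphi_u$ be the bilinear hat functions of a sublattice of spacing $l$. Choose successively unit vectors $v_u$ orthogonal to $S_x$, to $S_u$, and to the vectors already chosen at the eight neighbours of $u$. The field $v=\overline{\sum_u\varphi_uv_u}$ is orthogonal to $S_x$, has gradient $O(1/l)$, and satisfies $|v_y\cdot S_y|=O(\delta)$. Let $\eta\in[0,1]$ equal $1$ within distance $l$ of $x$, vanish beyond distance $2l$, and have gradient at most $1/l$. Put $w=\overline{\eta S_x+(1-\eta)v}$.

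In both cases $w$ has gradient $O(s)$ and equals $S_x$ within distance $l$ of $x$. Also $w_y\cdot S_x\ge0$ and $w_y\cdot S_y\ge-1/2$. Go from $S_x$ to $w$, and then from $w$ to $S$, by normalized linear interpolation.
\end{proof}

Put $\eps_1=\eps/(2C_0)$.

\begin{lemma}\label{l:low}
Let $(h,O)$ be admissible, $s\le2\eps_1$ and $S\in\cG(s)$. Then for $1\le k\le4$,
\begin{gather*}
|D_{x_1\dots x_k}W|\le Cs^{4-k}e^{-\frac\kappa2\diam(x_1,\dots,x_k)},\\
|O_x-S_x|\le Cs,\qquad |D_yO_x-o_{xy}\Pi_{S_y}|\le Cs\,e^{-\frac\kappa2|x-y|}.
\end{gather*}
If $\overline Y\in\cG(\eps_1)$, if $||Y_y|-1|\le\eps$ for all $y$, and if $|v|=1$, then at $Y$
\begin{equation}\label{e:const}
\begin{gathered}
\Big|\sum_yD_{x_1x_2x_3y}W[\cdot,\cdot,\cdot,v]\Big|\le C\eps\, e^{-\frac\kappa2\diam(x_1,x_2,x_3)},\\
\Big|\sum_yD_yO_x[v]\Big|\le 2+C\eps,\qquad
\Big|\sum_zD_{yz}O_x[\cdot,v]\Big|\le(BA_3+C\eps)e^{-\frac\kappa2|x-y|}.
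\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Write $x=x_1$ in the statements on $W$. For the first bounds, integrate repeatedly along the path of Lemma \ref{l:path}. Each integration brings a new point $y$ and a factor $C_0s|y-x|$. The sum over the new points costs a polynomial in the diameter, which half of the exponential absorbs.

For \eqref{e:const}, write $v=\Omega\overline Y_x+t\overline Y_x$ with $\Omega$ antisymmetric and $|\Omega|,|t|\le1$. Then $v=\Omega Y_y+tY_y+O(\eps(1+|x-y|))$ for every $y$. The error contributes $O(\eps)$. The derivatives of \eqref{e:ward} express the main terms through derivatives of one order lower. For $W$ these are $O(\eps)$, by the first part.
\end{proof}

\section{Large gradients}\label{s:large}

\begin{lemma}\label{l:large}
For each $s\in(0,\eps_1]$ there are $c_s,\rho_s,N_s>0$ such that the following holds for $\rho\ge\rho_s$, $N\ge N_s$ and all $n$. Suppose that $h$ satisfies \textup{(Q)} and \textup{(W)} on $\Lambda_n$, and that the measure $\mu=\mathrm{const}\cdot e^{-N\rho h}\1_{\cG(\eps)}dS$ has mass at most one. Then
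\[
\mu\big(\cG(\eps_1)\setminus\cG(s)\big)\le n^2e^{-c_sN\rho}.
\]
If $W=0$, the same bound holds for the probability of $\cG(s)^c$ under the Gibbs measure proportional to $e^{-N\rho h}dS$ on all of $\bS^\Lambda$.
\end{lemma}

\begin{proof}
Fix an edge $x_0\sim x_1$, and let $S\in\cG(\eps_1)$ satisfy $|S_{x_0}-S_{x_1}|\ge s$. When $W=0$ the argument does not use $S\in\cG(\eps_1)$, and it gives the second statement.

\smallskip\noindent{\sc Step 1} (Second variation).
Let $\eta_x=(1-\log_+|x-x_0|/\log R)_+$, so that $\|\nabla\eta\|^2\le C/\log R$. For a unit vector $v$ put $F_v(t)=h(S+t\eta v)$. The average of $F_v''(0)$ over an orthonormal basis is $\sum_{x,y}\eta_x\eta_y\tau_{xy}$, where $\tau_{xy}=N^{-1}\tr D_{xy}h$.

Differentiate the first identity in \eqref{e:ward} at $x$ in the direction $v$. Take $\Omega=v\otimes S_x-S_x\otimes v$ and average over the basis. This gives
\[
\sum_y\tau_{xy}\,S_x\cdot S_y=\frac1N\sum_yD_{xy}h[S_y,S_x]=O(1/N).
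\]
Hence the average of $F_v''(0)$ equals
\[
\frac12\sum_{x\ne y}\tau_{xy}\Big(\eta_x^2|S_x-S_y|^2-(\eta_x-\eta_y)^2\Big)+O(R^2/N).
\]
For $x\ne y$, Lemma \ref{l:low} gives $\tau_{xy}=Q_{xy}(1+O(1/N))+O(\eps^2e^{-\kappa|x-y|/2})$. We use the two relations
\begin{gather*}
(\eta S,Q\eta S)=-\frac12\sum_{x,y}Q_{xy}\Big((\eta_x-\eta_y)^2+\eta_x\eta_y|S_x-S_y|^2\Big),\\
\eta_x^2|S_x-S_y|^2\le2|\eta_xS_x-\eta_yS_y|^2+2(\eta_x-\eta_y)^2 .
\end{gather*}
They show that the average is at most
\[
-(a-C\eps^2)\|\nabla(\eta S)\|^2+C\|\nabla\eta\|^2+CR^2/N .
\]
Now $\|\nabla(\eta S)\|\ge s$. Choosing $R$ and then $N_s$ large, we find $v$ with $F_v''(0)\le-as^2/4$.

\smallskip\noindent{\sc Step 2} (Lowering the energy).
We have $|F_v'''|\le CR^2$ for $|t|\le\eps_1/20$. Take $|t|=cs^2/R^2$, with the sign for which $tF_v'(0)\le0$. Then $\widetilde S=\overline{S+t\eta v}$ lies in $\cG(\frac32\eps_1)$ and agrees with $S$ outside the ball of radius $R$. It satisfies $h(\widetilde S)\le h(S)-g$, where $g>0$ depends only on $s$.

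\smallskip\noindent{\sc Step 3} (Entropy).
Fix the spins outside the ball. Among the configurations of the event under consideration, choose $S$ minimizing $h$ up to $g/4$. For a small $\delta=\delta(s)$, every configuration whose spins in the ball are within $\delta$ of $\widetilde S$ lies in $\cG(2\eps_1)$ and has energy at most $h(S)-3g/4$. These configurations have uniform measure at least $(\delta/3)^{CR^2N}$. So the mass of the event in this fibre is at most $e^{-N\rho g/2}(3/\delta)^{CR^2N}$ times the mass of the fibre. Take $\rho_s$ large, integrate over the outside spins using $\mu(\cG(\eps))\le1$, and sum over the edges.
\end{proof}

\section{One renormalization step}\label{s:step}

Let $(h,O)$ be admissible on $\Lambda_{Kn}$, with $n\ge n_0$, and let $\rho\ge\rho_*$. Sites $x',y'$ of $\Lambda_n$ are $K\times K$ blocks of $\Lambda_{Kn}$. We write $d$ for distance in units of blocks.

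\subsection{Construction}

Let $P$ be the block average, and put
\[
L=Q+P^*P,\qquad \cA=L^{-1}P^*,\qquad Q^0=1-P\cA .
\]
The minimum over $Y$ of $(Y,QY)+\|Y'-PY\|^2$ is attained at $\cA Y'$ and equals $(Y',Q^0Y')$. The following lemma is proved in Appendix \ref{s:app}.

\begin{lemma}\label{l:gauss}
There are numerical constants $c_0\in(0,1]$ and $C_1$ with the following property. For any $\kappa,a,A_1>0$, for $K$ large depending on these, and for $n\ge n_0(K)$:
\begin{enumerate}
\item $Q^0$ is the periodization of a kernel with zero sum and the symmetries of the square. It satisfies $|Q^0(x')|\le C_1e^{-c_0|x'|}$, $\widehat{Q^0}(p)\ge c_0|p|^2$, and $1-Cn^{-2}\le\widehat{Q^0}(p_n)/|p_n|^2\le1$.
\item $\cA1=1$, and $|\cA_{xy'}|+K|\cA_{xy'}-\cA_{yy'}|\le C_1e^{-c_0d(x,y')}$ for $x\sim y$.
\item $|L^{-1}_{xy}|\le C_Ke^{-c_0d(x,y)}$ and $L^{-1}_{xx}=\frac1{2\pi}\log K+O(1)$. Also $(Y,LY)\ge a\|\nabla Y\|^2$ and $L\ge cK^{-2}$.
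\end{enumerate}
\end{lemma}

We now fix $\kappa=c_0/10$, $a=\min(c_0/2,1/3)$ and $A_1=2C_1+20$.

Given $S$, the block spins $S'\in\bS^{\Lambda_n}$ will be drawn with density proportional to $\exp(-\frac{N\rho}2\|S'-\overline{PS}\|^2)$. The normalization does not depend on $S$. To work in a linear space we also draw independent radial variables $\ell\sim\mathcal N(0,(N\rho L)^{-1})$ and put $Y_x=(1+\ell_x)S_x$. If $S$ has density proportional to $e^{-N\rho h}$, then on $\{\ell>-1\}$ the pair $(Y,S')$ has density proportional to $e^{-N\rho H}$, where
\begin{gather*}
J(S,S')=h(S)+\tfrac12\|S'-\overline{PS}\|^2,\\
H(Y,S')=J(\overline Y,S')+\tfrac12(\ell,L\ell)+\frac{N-1}{N\rho}\sum_x\log|Y_x|,\qquad \ell_x=|Y_x|-1 .
\end{gather*}
Define the background $\psi=\psi(S')=\overline{\cA S'}$, and set
\[
U(\zeta,S')=H(\psi+\zeta,S'),\qquad V(\zeta,S')=U(\zeta,S')-U(0,S')-\tfrac12(\zeta,L\zeta).
\]
Let $r=\eps^2$. Suppose $S'\in\cG(C_0\eps)$ and $|\zeta|_\infty\le2r$. By Lemma \ref{l:gauss}, $\psi$ has gradient at most $C\eps/K$, so $\overline{\psi+\zeta}\in\cG(\eps_1)$ and $U$ is defined. Moreover, for $k\le5$ and $x\sim y$,
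\begin{equation}\label{e:psi}
|D_{y_1'\dots y_k'}\psi_x|+K|D_{y_1'\dots y_k'}(\psi_x-\psi_y)|\le B\prod_{i=1}^ke^{-c_0d(x,y_i')} .
\end{equation}

Let $\chi(\zeta)_x=\chi_0(|\zeta_x|/r)\zeta_x$, where $\chi_0$ is smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Put
\[
V^\chi(\zeta,S')=V(\chi(\zeta),S'),\qquad U^\chi=U(0,S')+\tfrac12(\zeta,L\zeta)+V^\chi .
\]
Thus $U^\chi=U$ when $|\zeta|_\infty\le r$. For $S'\in\cG(\eps)$, let $\pi_{S'}$ be the probability measure proportional to $e^{-N\rho U^\chi}d\zeta$, and define
\[
h^\sharp(S')=-\frac1{N\rho}\log\int e^{-N\rho U^\chi(\zeta,S')}d\zeta,\qquad
O^\sharp(S')=\int PO\big(\psi+\chi(\zeta)\big)\,\pi_{S'}(d\zeta).
\]
These maps have all the symmetries. Hence the Hessian of $h^\sharp$ at $\be$ has the form $Q^\sharp_{x'y'}\Pi_\be$, where $Q^\sharp$ has zero row sums, and $O^\sharp(\be)=\fz\be$ for a scalar $\fz$. The output of the step is
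\begin{equation}\label{e:out}
\lambda=\frac{\widehat{Q^\sharp}(p_n)}{|p_n|^2},\qquad \rho'=\lambda\rho,\qquad h'=\frac{h^\sharp-h^\sharp(\be)}{\lambda},\qquad O'=\frac{O^\sharp}{\fz}.
\end{equation}

\subsection{Stochastic quantization of the fluctuation field}

For a derivative kernel $T$ with arguments $x_0,\dots,x_k$ in either lattice, put
\[
\nn T=\sup_{x_0}\sum_{x_1,\dots,x_k}e^{\kappa\diam_d(x_0,\dots,x_k)}\sup|T_{x_0\dots x_k}| .
\]
The inner supremum is over all fields and, when present, over time and noise. For a field valued map, $x_0$ is the output site. For a scalar function it may be any of the arguments. The diameter of a connected union of sets is at most the sum of their diameters, so this norm is submultiplicative under the chain rule.

\begin{lemma}\label{l:V}
For $S'\in\cG(\eps)$, $i\ge1$ and $i+j\le4$, we have $\nn{\p_\zeta^i\p_{S'}^jV^\chi}\le C_K\eps^{5-2i-j}$.
\end{lemma}

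\begin{proof}
By \eqref{e:psi} and Lemma \ref{l:low}, the derivatives of $V$ of orders $1$ to $4$ are bounded by $C_Ke^{-\frac{c_0}2\diam_d}$ for $S'\in\cG(C_0\eps)$ and $|\zeta|_\infty\le2r$.

We claim that at $(\zeta,S')=(0,\be)$ the derivatives $\p^2_\zeta V$ and $\p_\zeta\p^j_{S'}V$, $j\le2$, come only from the logarithm in $H$. They are then $O(C_K/\rho)$. Write $S=\overline{\be+u}$ and $S'=\overline{\be+u'}$ with $u,u'\perp\be$. The function $J$ is even in $(u,u')$, and
\[
J=\tfrac12(u,Qu)+\tfrac12\|u'-Pu\|^2+(\text{terms of order four}).
\]
The coordinate of $\psi(S')$ is $\cA u'$ up to terms of order three. So the gradient of $J$ in $S$ at $(\psi(S'),S')$ vanishes to third order in $u'$. The term $(\ell,L\ell)$ has zero gradient at $\zeta=0$, for every $S'$. Finally, the Hessian in $\zeta$ at $(0,\be)$ is $L$ in both the tangential and the radial directions, with no mixed term. This proves the claim.

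Take $\rho_*\ge\eps^{-3}$. Integrate in $S'$ along the path of Lemma \ref{l:path}, and then in $\zeta$ along a segment. We obtain
\[
\nn{\p_\zeta\p_{S'}^jV}\le C_K\eps^{3-j}\quad(j\le3),\qquad \nn{\p_\zeta^2V}\le C_K\eps .
\]
This is the stated bound, with $V$ in place of $V^\chi$, whenever the exponent is positive. The other cases follow from boundedness. Since $|D^i\chi|\le Cr^{1-i}$, composition with $\chi$ preserves the bound.
\end{proof}

\begin{lemma}\label{l:SQ}
On one probability space there are a field $Z\sim\mathcal N(0,(N\rho L)^{-1})^{\otimes N}$ and fields $\zeta(S')\sim\pi_{S'}$, which are $C^3$ in $S'\in\cG(\eps)$, such that
\begin{equation}\label{e:Dz}
\nn{D^j\zeta}\le C_K\eps^{3-j}\quad(j=1,2,3),\qquad \|\zeta_x(\be)-Z_x\|_{L^4}\le C_K\eps\rho^{-1/2}.
\end{equation}
Moreover, for scalar functions $F$,
\begin{equation}\label{e:poin}
\pi_{S'}(|\zeta|_\infty\ge r)\le(Kn)^2e^{-c_\eps N\rho},\qquad
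\Var_{\pi_{S'}}F\le\frac{CK^2}{N\rho}\int\sum_x|D_xF|^2\,d\pi_{S'} .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:V}, $\p_\zeta^2U^\chi\ge L/2\ge cK^{-2}$. The variance bound is therefore the Brascamp--Lieb inequality \cite{BL}. Also, $\pi_{S'}$ is the unique invariant measure of
\[
d\zeta=-\big(\zeta+L^{-1}\p_\zeta V^\chi(\zeta,S')\big)dt+\sqrt{2/(N\rho)}\,L^{-1/2}dB_t ,
\]
where $B_t$ is a standard Brownian motion. Let $Z(t)$ be the stationary solution with $V^\chi$ omitted. The stationary solution of the full equation solves
\begin{equation}\label{e:fix}
\zeta(t)=Z(t)-\int_{-\infty}^te^{-(t-s)}L^{-1}\p_\zeta V^\chi(\zeta(s),S')\,ds .
\end{equation}
On bounded paths $\zeta-Z$ this is a contraction with constant $C_K\eps$, and it is of class $C^3$ in $(\zeta-Z,S')$. So the solution is $C^3$ in $S'$. We take $\zeta(S')=\zeta(0)$ and $Z=Z(0)$.

We have $|\zeta-Z|_\infty\le C_K\eps^3\le r/2$, and $|Z_x|^2$ is $L^{-1}_{xx}/(N\rho)$ times a $\chi^2_N$ variable. This gives the tail bound.

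Differentiate \eqref{e:fix} $j$ times. The term $\p_\zeta^2V^\chi D^j\zeta$ is absorbed on the left. Each other term is $\p_\zeta^{1+i}\p_{S'}^kV^\chi$ applied to lower derivatives $D^{j_1}\zeta,\dots,D^{j_i}\zeta$, with $k+\sum j_l=j$. By induction its norm is at most
\[
C_K\,\eps^{3-2i-k}\,\eps^{3i-\sum j_l}=C_K\eps^{3-j+i}.
\]
At $S'=\be$ we have $\p_\zeta V^\chi(0,\be)=O(C_K/\rho)$. So \eqref{e:fix} gives
\[
\sup_x\|\zeta_x-Z_x\|_{L^4}\le C_K\Big(\rho^{-1}+\eps\sup_x\|\zeta_x\|_{L^4}\Big).
\]
Since $\|Z_x\|_{L^4}\le C_K\rho^{-1/2}$, the last bound in \eqref{e:Dz} follows.
\end{proof}

\subsection{Stability of the class}

\begin{proposition}\label{p:stab}
The constants $A_2,A_3,A_4$ can be chosen so that $(h',O')$ is admissible on $\Lambda_n$, and $\lambda,\fz\in[0.9,1.1]$.
\end{proposition}

\begin{proof}
{\sc Step 1} (Quadratic part).
Put $F=h^\sharp-U(0,\cdot)$. Then $DF=\E\,\p_{S'}V^\chi(\zeta(S'),S')$. Differentiate this formula. In $D^kF$, a term with $i\ge1$ derivatives of $\zeta$ as factors has norm at most $C_K\eps^{5-k+i}$, by Lemma \ref{l:V} and \eqref{e:Dz}. Also $V(0,\cdot)=0$, so $\nn{\p_{S'}^2V^\chi}\le C_Kr\eps$. Therefore
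\begin{equation}\label{e:F}
\nn{D^2F}\le C_K\eps^3,\qquad \nn{D^4h^\sharp-\E\,(\p_{S'}^4U)(\chi(\zeta),S')}\le C_K\eps^2 .
\end{equation}
The Hessian of $U(0,\cdot)$ at $\be$ is $Q^0\Pi_\be$. Lift $Q^\sharp-Q^0$ to $\Z^2$ by sharing each value equally among the shortest representatives. The lift is even and has zero sum, so its symbol is at most $C_K\eps^3|p|^2$ in absolute value. By Lemma \ref{l:gauss}(1), $\lambda\in[0.9,1.1]$ and $Q'=Q^\sharp/\lambda$ satisfies (Q).

\smallskip\noindent{\sc Step 2} (Fourth derivatives).
Write $U=U_0+W(\psi+\zeta)$. The function $U_0$ is smooth, so
\[
\p_{S'}^4U_0(\chi(\zeta),S')=\p^4_{S'}U_0(0,S')+O(C_Kr),
\]
and
\[
U_0(0,S')=-\frac14\sum_{x,y}Q_{xy}|\psi_x-\psi_y|^2+\frac12\|S'-\overline{P\psi}\|^2 .
\]
In the first sum, the two factors $1/K$ from \eqref{e:psi} compensate the $K^2$ sites in a block. So the fourth derivative of $U_0(0,\cdot)$ is at most $Be^{-\kappa\diam}$.

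In $\p_{S'}^4W(\psi+\chi(\zeta))$, the terms containing $D^kW$ with $k\le3$ are $O(C_K\eps)$ by Lemma \ref{l:low}. There remains
\[
\sum_{x_1,\dots,x_4}D_{x_1\dots x_4}W[w^1_{x_1},w^2_{x_2},w^3_{x_3},w^4_{x_4}],\qquad w^i=D_{y_i'}\psi[v_i],\quad|v_i|=1 .
\]
For $i=2,3,4$ write $w^i_{x_i}=w^i_{x_1}+(w^i_{x_i}-w^i_{x_1})$. If a term contains $w^i_{x_1}$, sum over $x_i$ first. By \eqref{e:const} such terms are $O(C_K\eps)$. The term with three differences is $O(K^2\cdot K^{-3})$, by \eqref{e:psi}. Altogether
\[
|D_{y_1'\dots y_4'}h^\sharp|\le(B+C/K+C_K\eps)\,e^{-\kappa\diam(y_1',\dots,y_4')}.
\]
Division by $\lambda$ and subtraction of $\frac12(S',Q'S')$ only change the constants. So $W'=h'-\frac12(S',Q'S')$ obeys the same bound, and we may take $A_2=B+1$.

The function $W'(\overline{\be+u'})$ is even in $u'\perp\be$, and its value and Hessian at $0$ vanish. So its first three derivatives vanish there. This proves (W).

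\smallskip\noindent{\sc Step 3} (The observable).
By Lemma \ref{l:low}, $\fz=1+O(\eps)$ and $|O'_{x'}|\le2$. By \eqref{e:Dz}, the first two derivatives of $\psi+\chi(\zeta(S'))$ differ from those of $\psi$ by at most $C_K\eps$ in norm. In $\sum_yD_yO_x[w_y]$ and $\sum_{y,z}D_{yz}O_x[w_y,\tilde w_z]$, split the last argument into its value at $x$ and a difference. Use \eqref{e:const} for the value and \eqref{e:psi} for the difference. Since $P$ is an average, we get
\begin{align*}
|D_{y'}O'_{x'}|&\le(B+C/K+C_K\eps)\,e^{-\kappa|x'-y'|},\\
|D_{y'z'}O'_{x'}|&\le(BA_3+C/K+C_K\eps)\,e^{-\kappa\diam(x',y',z')}.
\end{align*}
Take $B\ge3$, $A_3=B+1$ and $A_4=BA_3+1$.
\end{proof}

\subsection{Asymptotic freedom}

\begin{proposition}\label{p:flow}
Let $b_N=\frac{N-2}{2\pi N}$. Then
\begin{equation}\label{e:flow}
\rho-b_N\log K-C-C\rho n^{-2}\le\rho'\le\rho-b_N\log K+C .
\end{equation}
\end{proposition}

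The constant $C$ does not depend on $K$, so $\rho$ decreases when $K$ is large.

\begin{proof}
Fix orthonormal vectors $\be,v$, and let $\Omega=v\otimes\be-\be\otimes v$. Put $p=|p_n|$, $\theta'_{x'}=\cos(p_n\cdot x')$ and $\theta=\cA\theta'$. Then
\[
\|\theta'\|^2=n^2/2,\qquad|\theta_x-\theta_y|\le Cp|x-y|/K,\qquad |\theta_x-\theta'_{x'}|\le Cp\quad(x\in x').
\]
We compute $(\theta',Q^\sharp\theta')$ as the second derivative of $h^\sharp(S'_t)$ at $t=0$, where $S'_t=e^{t\theta'\Omega}\be$.

In the integral defining $h^\sharp$, substitute $\zeta\mapsto e^{t\theta\Omega}\zeta$, and put $\Psi(t)=U^\chi(e^{t\theta\Omega}\zeta,S'_t)$. Dots denote derivatives at $t=0$, and expectations are under $\pi_\be$. Then
\begin{equation}\label{e:2nd}
(\theta',Q^\sharp\theta')=\E\ddot\Psi-N\rho\Var\dot\Psi .
\end{equation}
We have $\psi(S_t')=e^{t\theta\Omega}\be+O(t^3)$, and $\chi$ commutes with rotations. So, up to $O(t^3)$ and terms independent of $t$,
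\[
\Psi(t)=J(e^{t\theta\Omega}S,S'_t)+\Xi(t),\qquad S=\overline{\be+\chi(\zeta)} .
\]
Here $\Xi(t)$ is the value of $\frac12(\zeta,L\zeta)-\frac12(\chi(\zeta),L\chi(\zeta))$ at $e^{t\theta\Omega}\zeta$.

\smallskip\noindent{\sc Step 1} (Moments).
Let $u=\Pi_\be S$. By \eqref{e:Dz}, $\|u_x-\Pi_\be Z_x\|_{L^2}\le C_K\eps\rho^{-1/2}$ and $\E|\zeta_x|^4\le C_K\rho^{-2}$. Let $\Pi$ be the projection onto the span of $\be$ and $v$. Lemma \ref{l:gauss}(3) gives, with constants independent of $K$,
\begin{equation}\label{e:mom}
\begin{gathered}
\E|S_x-S_y|^2\le\frac{C|x-y|^2}\rho,\qquad \E|\Pi S_x|^2=1-\frac{b_N\log K+O(1)}{\rho},\\
\E\, S_x\cdot\be=\lambda_0+O(1/\rho),\qquad \E|P(\varphi u)_{x'}|^2\le\frac{C|\varphi|_\infty^2}\rho .
\end{gathered}
\end{equation}
Here $\lambda_0=1-\frac{N-1}{4\pi N\rho}\log K$, and $\varphi$ is any deterministic function.

\smallskip\noindent{\sc Step 2} (The mean).
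The quadratic part of $h$ contributes $-\frac12\sum Q_{xy}(\theta_x-\theta_y)^2\,\Pi S_x\cdot\Pi S_y$ to $\ddot\Psi$. By \eqref{e:mom}, its mean is
\[
(\theta,Q\theta)\Big(1-\frac{b_N\log K}\rho\Big)+O(n^2p^2/\rho).
\]

By \eqref{e:ward}, $W$ contributes $-\frac12\sum(\theta_x-\theta_y)^2D_{xy}W[\Omega S_x,\Omega S_y]$. All spins are within $Cr$ of $\be$, so we may expand along the segment from the constant configuration $S_x$ to $S$. This gives
\[
|D_{xy}W(S)|\le C\sum_{z,w}e^{-\kappa\diam(x,y,z,w)}|S_z-S_x|\,|S_w-S_x| .
\]
So the mean contribution of $W$ is $O(n^2p^2/\rho)$.

A block $x'$ contributes the second derivative of $1-\be\cdot\overline{P(e^{tp\varphi\Omega}S)}_{x'}$, where $\varphi=(\theta-\theta'_{x'})/p$ is bounded on the block. This is $p^2$ times a smooth function of the three vectors $P(\varphi^kS)_{x'}$, $k=0,1,2$, and that function is unchanged when all three are divided by $\lambda_0$. By \eqref{e:mom} and the symmetry $u\mapsto-u$, the vectors $P(\varphi^k(S/\lambda_0-\be))_{x'}$ have mean $O(1/\rho)$ and second moment $O(1/\rho)$. By Taylor's formula, the mean contribution of all blocks is $\|P\theta-\theta'\|^2+O(n^2p^2/\rho)$.

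Each term of $\ddot\Xi$ carries a factor $L_{xy}(\theta_x-\theta_y)^2$, and vanishes unless $|\zeta_x|>r$ or $|\zeta_y|>r$. Hence $\E|\ddot\Xi|\le C_\eps n^2p^2/\rho^2$.

\smallskip\noindent{\sc Step 3} (The variance).
The first variation $\dot J$ is odd in $u$. Its linear term is $(u\cdot v,\,Q\theta+P^*(P\theta-\theta'))$, which is zero. So the gradient of $\dot J$ vanishes to second order in $u$. That gradient is also linear in $(\theta,\theta')$ and vanishes when both equal the same constant. The gradient of $\dot\Xi$ has these two properties as well. Therefore
\[
|D_y\dot\Psi|\le C_\eps\,p\sum_ze^{-cd(y,z)}|\zeta_z|^2 ,
\]
and \eqref{e:poin} gives $N\rho\Var\dot\Psi\le C_\eps n^2p^2/\rho^2$.

\smallskip
Finally, $(\theta,Q\theta)+\|P\theta-\theta'\|^2=(\theta',Q^0\theta')$ and $P\theta-\theta'=-Q^0\theta'$. For $\rho_*$ and $n_0$ large, \eqref{e:2nd} becomes
\[
\widehat{Q^\sharp}(p_n)=\widehat{Q^0}(p_n)-p^2\,\frac{b_N\log K+O(1)}\rho .
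\]
Now use Lemma \ref{l:gauss}(1).
\end{proof}

\section{Iteration}\label{s:iter}

From now on $K$ and $\eps$ are fixed, $N\ge N_1$, and constants may depend on $K$, $\eps$ and the test functions, unless they are called absolute. Let $M=K^{j_*}n$ and $n_j=M/K^j$, where $n\ge n_0$ and $\frac18\log n\ge2\rho_*$.

The measure \eqref{e:nu} is proportional to $e^{-N\rho_0h_0}dS$. Here $h_0$ is the nearest neighbour action, normalized as in (Q), and $\rho_0=\beta(1+O(M^{-2}))$. With $O_0(S)=S$, the pair $(h_0,O_0)$ is admissible. As long as $\rho_j\ge\rho_*$, we define $(\rho_{j+1},h_{j+1},O_{j+1})$ by \eqref{e:out}. Let $\fz_j$ be the product of the first $j$ factors $\fz$.

Call $\beta$ \emph{good} if the recursion is defined up to $j_*$ and $\rho_{j_*}\ge\frac18\log n$. For $K$ and $N_1$ large, \eqref{e:flow} gives $\rho_j\ge\rho_{j+1}+\frac18\log K$. Hence for good $\beta$,
\begin{equation}\label{e:rhoj}
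\rho_j\ge\tfrac18\log n_j\qquad(0\le j\le j_*).
\end{equation}

Large $\beta$ are good, because $\lambda\ge0.9$. The recursion consists of finite dimensional integrals, so $\rho_j$ is continuous in $\beta$ wherever it is defined. Let $\beta^-$ be the infimum of those $\beta$ for which $[\beta,\infty)$ consists of good values. By \eqref{e:rhoj}, the recursion remains defined in a neighbourhood of $\beta^-$. Thus
\begin{equation}\label{e:beta-}
\text{every $\beta\ge\beta^-$ is good, and $\rho_{j_*}=\tfrac18\log n$ at $\beta=\beta^-$.}
\end{equation}
As for $S$, we write $O_j(f)=\int_{\T^2}fO_j$.

\begin{proposition}\label{p:iter}
Let $\beta$ be good, let $S\sim\nu_{N,M,\beta}$, and write $(\rho,h,O)=(\rho_{j_*},h_{j_*},O_{j_*})$. On an enlarged probability space there are a configuration $S^*$ on $\Lambda_n$ and an event $\cE$ such that
\[
\bP(S^*\in dS,\ \cE)=\mathrm{const}\cdot e^{-N\rho h}\1_{\cG(\eps)}dS,\qquad \bP(\cE,\ S^*\in\cG(\eps_1))\ge1-n^{-cN}.
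\]
For real trigonometric polynomials $f,g$ there is an $O(N)$ invariant $C^1$ function $\cR$ on $\cG(\eps)$, with $|\cR|\le C/n$ and $\sum_x|D_x\cR|^2\le C/n^4$, such that
\begin{equation}\label{e:iter}
\Big\|\fz_{j_*}^{-2}\,S(f)\cdot S(g)-\big(O(f)\cdot O(g)+\cR\big)(S^*)\,\1_\cE\Big\|_{L^2}\le\frac C{n\sqrt N}.
\end{equation}
The constants do not depend on $N$, $M$, $n$ or $\beta$.
\end{proposition}

\begin{proof}
{\sc Step 1} (The block spins).
Put $S^0=S$ and $\cE_0=\{S^0\in\cG(\eps)\}$. Suppose that
\[
\bP(S^j\in dS,\ \cE_j)=\mathrm{const}\cdot e^{-N\rho_jh_j}\1_{\cG(\eps)}dS .
\]
Draw $S^{j+1}=S'$ and $\ell$ as in Section \ref{s:step}, and put $\zeta=Y-\psi(S')$. Consider the part of $\cE_j$ where $\ell>-1$, $S'\in\cG(\eps)$ and $|\zeta|_\infty<r$. There the pair $(\zeta,S')$ has density proportional to $e^{-N\rho_jU}=e^{-N\rho_jU^\chi}$. All such pairs occur, since $\overline{\psi+\zeta}\in\cG(\eps)$.

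By \eqref{e:poin} and \eqref{e:rhoj}, $\pi_{S'}(|\zeta|_\infty<r)\ge1-\delta_j$, where $\delta_j=n_j^{-cN}\le1/2$. Using an independent coin, keep the outcome with probability $(1-\delta_j)/\pi_{S'}(|\zeta|_\infty<r)$. Call the resulting event $\cE_{j+1}$. On this event $S^{j+1}$ has density exactly proportional to $e^{-N\rho_jh^\sharp}\1_{\cG(\eps)}$, and hence to $e^{-N\rho_{j+1}h_{j+1}}\1_{\cG(\eps)}$. Given $S^{j+1}$ and $\cE_{j+1}$, we have $S^j=\overline{\psi+\zeta}$, where $\zeta$ has the law $\pi_{S'}$ conditioned on $|\zeta|_\infty<r$.

\smallskip\noindent{\sc Step 2} (Little mass is lost).
Let $t$ be a small absolute multiple of $r$, and put $s=t/K$. We take $\rho_*\ge\rho_s$ and $N_1\ge N_s$ in Lemma \ref{l:large}.

Except with probability $n_j^{-cN}$, we have $|\ell|_\infty\le t$ and $|S'-\overline{PS^j}|_\infty\le t$. For the second bound, compare with a spherical cap of radius $t/2$, whose measure is at least $(t/6)^N$. If also $S^j\in\cG(s)$, then Lemma \ref{l:gauss}(2) gives $|\zeta|_\infty<r$ and $S'\in\cG(r)\subset\cG(\eps_1)$. So, with $q_j=\bP(\cE_j,\ S^j\notin\cG(s))$,
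\[
\bP(\cE_j\setminus\cE_{j+1})+\bP(\cE_{j+1},\ S^{j+1}\notin\cG(\eps_1))\le q_j+n_j^{-cN}.
\]
The law of $S^{j+1}$ on $\cE_{j+1}$ has mass at most one. So Lemma \ref{l:large} and \eqref{e:rhoj} give $q_{j+1}\le q_j+n_{j+1}^{-cN}$. The second part of that lemma bounds $q_0$ and $\bP(\cE_0^c)$ by $M^{-cN}$. Summing the geometric series, and decreasing $c$, we obtain
\begin{equation}\label{e:loss}
q_j+\bP(\cE_j^c)\le n_j^{-cN}.
\end{equation}
Take $S^*=S^{j_*}$ and $\cE=\cE_{j_*}$.

\smallskip\noindent{\sc Step 3} (The observable).
Define functions $X_j$ on $\cG(\eps)\subset\bS^{\Lambda_{n_j}}$ by
\[
X_0=S(f)\cdot S(g),\qquad X_{j+1}(S')=\E\,X_j\big(\psi+\chi(\zeta(S'))\big),
\]
and write $X_j=\fz_j^2\,(O_j(f)\cdot O_j(g)+\cR_j)$. Then $\cR_0=0$. We claim that $|\cR_j|\le C/n_j$ and $\|D\cR_j\|\le C/n_j^2$, where $\|D\cR\|^2=\sum_x|D_x\cR|^2$.

Put $n'=n_{j+1}$ and $G_f=O_j(f)(\psi+\chi(\zeta))$. The function $f$ differs from its averages over the cells of $\Lambda_{n'}$ by $O(1/n')$. Hence
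\[
\E G_f=\fz\, O_{j+1}(f)+\Delta_f,\qquad|\Delta_f|\le C/n',\qquad|D_{y'}\Delta_f|\le C/n'^3 .
\]
Also $|D_{y'}G_f|\le C/n'^2$ pathwise, by \eqref{e:Dz}. Summing \eqref{e:poin} over the $N$ components gives $\E|G_f-\E G_f|^2\le C/n'^2$. Now
\begin{align*}
\fz^2\cR_{j+1}={}&\E\,\cR_j(\psi+\chi(\zeta))+\fz\,O_{j+1}(f)\cdot\Delta_g+\fz\,\Delta_f\cdot O_{j+1}(g)\\
&+\Delta_f\cdot\Delta_g+\E\,(G_f-\E G_f)\cdot(G_g-\E G_g).
\end{align*}
Every term but the first is $O(1/n')$, and its derivative at each site is $O(1/n'^3)$. By \eqref{e:psi} and \eqref{e:Dz}, the derivative of $S'\mapsto\psi+\chi(\zeta)$ has $\ell^2$ operator norm at most $C'K$, with $C'$ absolute. Thus
\[
\sup|\cR_{j+1}|\le2\sup|\cR_j|+C/n',\qquad \sup\|D\cR_{j+1}\|\le C'K\sup\|D\cR_j\|+C/n'^2 .
\]
Since $n_j=Kn'$ and $K$ is large, the claim follows by induction.

By the claim, \eqref{e:poin} and the last sentence of Step 1,
\[
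\big\|\big(X_j(S^j)-X_{j+1}(S^{j+1})\big)\1_{\cE_{j+1}}\big\|_{L^2}\le\frac{C\fz_j^2}{n_j\sqrt N}.
\]
On $\cE_0^c$ and on $\cE_j\setminus\cE_{j+1}$ we use $|X_j|\le C\fz_j^2$ and \eqref{e:loss}. Since $\fz_j^2\le2^{j_*-j}\fz_{j_*}^2$, the sum over $j$ gives \eqref{e:iter}, with $\cR=\cR_{j_*}$.
\end{proof}

\section{The limit $N\to\infty$ on the last lattice}\label{s:last}

\subsection{The Gram matrix}

Keep the notation of Proposition \ref{p:iter}, and let $N\ge10^4n^2$. Put $N'=N-n^2-1$ and $\tilde\rho=N\rho/N'$. Let $\Gamma_{xy}=S^*_x\cdot S^*_y$. Every $O(N)$ invariant function of $S^*$ is a function of $\Gamma$.

For independent uniform spins, the off-diagonal entries of $\Gamma$ have density proportional to $(\det\Gamma)^{N'/2}$; see \cite[Section 5.1]{Mu}. Conditionally on $\cE$ and $S^*\in\cG(\eps_1)$, the density of $\Gamma$ is therefore proportional to $e^{-N'I}$, where
\[
I(\Gamma)=\tilde\rho\big(\tfrac12\tr(Q\Gamma)+W(\Gamma)\big)-\tfrac12\log\det\Gamma .
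\]
Its domain is the convex set
\[
\cD=\{\Gamma\ge0:\ \Gamma_{xx}=1,\ 2-2\Gamma_{xy}\le\eps_1^2\text{ for }x\sim y\}.
\]

Let $v,v'$ be orthonormal vectors that are orthogonal to all spins. Adding $\theta v+\theta'v'$ to the configuration adds $\theta\otimes\theta+\theta'\otimes\theta'$ to $\Gamma$. So for $\Gamma>0$ and symmetric $X$ with zero diagonal,
\[
W'(\Gamma)[X]=\tfrac12\tr(TX),\qquad W''(\Gamma)[X,X]=\tfrac14\sum D_{xyzw}W[v,v,v',v']X_{xy}X_{zw},
\]
where $T_{xy}=D_{xy}W[v,v]$ for $x\ne y$. We choose the diagonal of $T$ so that its rows sum to zero. Put $\omega_{xy}=e^{-\kappa|x-y|/2}$ and $[X]^2=\sum\omega_{xy}X_{xy}^2$. By Lemma \ref{l:low}, with absolute constants,
\begin{equation}\label{e:T}
|T_{xy}|\le C\eps^2\omega_{xy},\qquad|W''(\Gamma)[X,X]|\le C[X]^2 .
\end{equation}

\begin{lemma}\label{l:saddle}
There is a matrix $\Gamma_*$ in the interior of $\cD$, invariant under the lattice symmetries, with
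\begin{equation}\label{e:saddle}
\Gamma_*^{-1}=\tilde\rho\,(Q+T(\Gamma_*))+\sigma,\qquad0<\sigma\le1 .
\end{equation}
Let $\mathcal H(\Gamma)$ be the relative entropy of $\mathcal N(0,\Gamma)$ with respect to $\mathcal N(0,\Gamma_*)$. Then on $\cD$
\begin{equation}\label{e:coer}
\tfrac12\mathcal H(\Gamma)\le I(\Gamma)-I(\Gamma_*)\le\tfrac32\mathcal H(\Gamma).
\end{equation}
Moreover, with $\|X\|_*^2=\frac12\tr(\Gamma_*^{-1}X\Gamma_*^{-1}X)$, we have $\tilde\rho\,|W''(\Gamma)[X,X]|\le C\rho^{-1}\|X\|_*^2$.
\end{lemma}

\begin{proof}
All constants in this proof are absolute.

\smallskip\noindent{\sc Step 1} (A critical point).
Let $\Gamma_*$ minimize $I$ among the invariant matrices in $\cD$. For such a matrix, let $\delta=2-2\Gamma_{xy}$ for $x\sim y$. Integrating $W'$ along the segment from the matrix of ones gives $|W|\le C\eps^2n^2\delta$. So $h$ is comparable to $n^2\delta$. Also $\log\det\Gamma\le0$.

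The matrix with all off-diagonal entries $1-1/\rho$ has $I\le Cn^2\log\rho$. Hence $\Gamma_*>0$, and its value of $\delta$ is at most $C\rho^{-1}\log\rho<\eps_1^2$. So $\Gamma_*$ is an interior point.

The matrix $\tilde\rho(Q+T)-\Gamma_*^{-1}$ is invariant, and it is orthogonal to all invariant matrices with zero diagonal. It is therefore a multiple $-\sigma$ of the identity. The constant mode shows that $\sigma>0$. By \eqref{e:T}, $(Y,(Q+T)Y)\ge\frac a2\|\nabla Y\|^2$. This gives $\sigma\le1$, since $\Gamma_*$ has unit diagonal. It also gives
\begin{equation}\label{e:IR}
\|\nabla\Gamma_*\nabla^*\|_{\rm op}\le C/\rho .
\end{equation}

\smallskip\noindent{\sc Step 2} (The entropy dominates).
Let $X=\Gamma-\Gamma_*$. By \eqref{e:saddle} and \eqref{e:T},
\[
|I(\Gamma)-I(\Gamma_*)-\mathcal H(\Gamma)|\le C\rho[X]^2 .
\]
Let $\gamma_{xy}$ be the signed indicator of a shortest path from $x$ to $y$, so that $X_{xy}=-\frac12(\gamma_{xy},\nabla X\nabla^*\gamma_{xy})$. For $t>0$ put
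\[
F=-t\sum_{x,y}\omega_{xy}X_{xy}\,\gamma_{xy}\otimes\gamma_{xy},\qquad \widetilde F=\Gamma_*^{1/2}\nabla^*F\nabla\,\Gamma_*^{1/2}.
\]
Since $|X_{xy}|\le\eps^2|x-y|^2$, we have $\|F\|_{\rm op}\le Ct\eps^2$. The Cauchy--Schwarz inequality gives $\|F\|_{\rm HS}\le Ct[X]$.

Take $t=\rho/\eps$. Then $\|\widetilde F\|_{\rm op}\le1/2$ by \eqref{e:IR}. Apply the variational formula for relative entropy to the function $Y\mapsto\frac12(\nabla Y,F\nabla Y)$:
\[
\mathcal H(\Gamma)\ge\tfrac12\tr(F\nabla X\nabla^*)-\tfrac12\|\widetilde F\|_{\rm HS}^2\ge\Big(t-\frac{Ct^2}{\rho^2}\Big)[X]^2\ge\frac{\rho}{2\eps}[X]^2 .
\]
This proves \eqref{e:coer}. Finally, for any symmetric $X$ with zero diagonal, \eqref{e:IR} gives $[X]\le C\|\nabla X\nabla^*\|_{\rm HS}\le C\rho^{-1}\|X\|_*$. With \eqref{e:T} this gives the last statement.
\end{proof}

Fix $n$, and let $\rho$ stay in a bounded interval. By \eqref{e:saddle} and \eqref{e:IR}, $\Gamma_*$ then ranges over a compact subset of the interior of $\cD$. So \eqref{e:coer} and Proposition \ref{p:iter} show that, for each $\delta>0$ and all large $N$,
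\begin{equation}\label{e:conc}
\bP\big(\cE,\ \|\Gamma-\Gamma_*\|_*\le\delta\big)\ge1-e^{-c'N}.
\end{equation}
Here $c'>0$ and the threshold for $N$ depend on $n$, $\delta$ and the interval, but not on $M$ or $\beta$.

\subsection{Proof of Theorem \ref{th:1}}

Given a large power of two $n_1$, every $M\ge n_1$ can be written as $K^{j_*}n$ with $n_1\le n<Kn_1$. Below, $o(1)$ denotes a quantity that tends to zero when first $N\to\infty$ and then $n_1\to\infty$, uniformly in $M\ge n_1$ and in the values of $\beta$ considered. Let $\rho^+\ge\log n$ be at least the constant $\rho_s$ of Lemma \ref{l:large} for $s=n^{-2}$.

\smallskip\noindent{\sc Step 1} (The gap equation).
Write $\Gamma_*(x,y)=\sum_k\gamma(k)e^{2\pi ik\cdot(x-y)/n}$. By \eqref{e:T} and symmetry, the symbol of $Q+T(\Gamma_*)$ is $\alpha|p|^2+O(|p|^4)$, with $\alpha=1+O(\eps^2+n^{-2})$. Put $\rho_e=\alpha\tilde\rho\in[0.99\rho,1.01\rho]$ and $m_*^2=n^2\sigma/\rho_e$. Then $m_*\le n$, and \eqref{e:saddle} reads
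\begin{equation}\label{e:gamma}
\gamma(k)=\frac{1+O(|k|^2/n^2)}{\rho_e\,(m_*^2+4\pi^2|k|^2)} .
\end{equation}
The constraint $\sum_k\gamma(k)=1$ becomes
\[
\rho_e=\frac1{m_*^2}+\frac1{2\pi}\log\frac n{1+m_*}+O(1).
\]
For large $n$ we deduce:
\begin{itemize}
\item[(a)] if $\rho\ge\frac18\log n$, then $m_*\le n^{1/4}$ and $\gamma(0)\ge n^{-2/3}$;
\item[(b)] if $\rho=\frac18\log n$, then $m_*\ge n^{1/5}$;
\item[(c)] if $\rho\ge\log n$, then $m_*^2\le2/\log n$.
\end{itemize}

\smallskip\noindent{\sc Step 2} (The microscopic field).
Consider a configuration with Gram matrix $\Gamma_*$. By \eqref{e:IR} it lies in $\cG(C\rho^{-1/2})$. Let $v$ be a unit vector orthogonal to all its spins. Apply \eqref{e:ward} with $\Omega=v\otimes w-w\otimes v$, where $w$ is in the span of the spins. This gives
\[
O_x=\sum_y\big(v\cdot D_yO_x[v]\big)S_y .
\]
The coefficients are translation invariant. By Lemma \ref{l:low}, their symbol is $1+O(\rho^{-1/2}+|p|)$. So at $\Gamma_*$, for fixed $k,l$,
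\begin{equation}\label{e:Ok}
O(\phi_k)\cdot O(\phi_{-l})=\delta_{kl}\,\gamma(k)\big(1+O(\rho^{-1/2}+n^{-1})\big).
\end{equation}
The left side is bounded. It is also continuous in $\Gamma$, uniformly in $N$, because $O$ is locally Lipschitz and the configuration can be taken to be $\Gamma^{1/2}$.

Let $\beta$ be good, with $\rho\le\rho^+$. We combine \eqref{e:iter}, \eqref{e:conc} and \eqref{e:Ok}. By (a), the errors $O(1/n)$ are negligible compared with $\gamma(0)$. We obtain $G(0)=\fz_{j_*}^2\gamma(0)(1+o(1))$, and
\begin{equation}\label{e:gram}
\frac{S(\phi_k)\cdot S(\phi_{-l})}{G(0)}=\delta_{kl}\,\frac{m_*^2}{m_*^2+4\pi^2|k|^2}+o(1)\qquad\text{in }L^1 .
\end{equation}

\smallskip\noindent{\sc Step 3} (The renormalization condition).
Let $\beta\ge\beta^-$. If $\rho\ge\rho^+$, then by Lemma \ref{l:large}, $S^*\in\cG(n^{-2})$ with probability $1-o(1)$. On that event $|O(1)|\ge1/2$ and $|O(\phi_{(1,0)})|\le C/n$, by Lemma \ref{l:low}. So \eqref{e:iter} shows that $G((1,0))/G(0)=o(1)$. If $\log n\le\rho\le\rho^+$, the same follows from \eqref{e:gram} and (c).

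At $\beta=\beta^-$ the ratio is $1-o(1)$, by \eqref{e:beta-}, \eqref{e:gram} and (b). It is continuous in $\beta$. Hence $\beta_{N,M}$ exists and exceeds $\beta^-$. At $\beta=\beta_{N,M}$ we have
\begin{equation}\label{e:window}
\tfrac18\log n\le\rho\le\log n,\qquad m_*=m+o(1).
\end{equation}

\smallskip\noindent{\sc Step 4} (Convergence).
By \eqref{e:gram} and \eqref{e:window}, $X(f,g)\to\cC(f,g)$ in $L^1$ as $\min(N,M)\to\infty$, for all real trigonometric polynomials $f,g$. The vectors $\Phi(f_1),\dots,\Phi(f_q)\in\R^N$ have a jointly $O(N)$ invariant law. Given their Gram matrix, they are therefore fixed linear combinations of a uniformly random orthonormal frame. Any fixed block of $\sqrt N$ times such a frame converges to a matrix of independent standard Gaussians. So the finite dimensional distributions of $(\Phi_1,\dots,\Phi_k)$ converge to those of $\nu^{\otimes k}$.

Griffiths' first inequality gives $\E\,S_x\cdot S_y\ge0$, and so $G(k)\le G(0)$. Hence
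\begin{equation}\label{e:tight}
\E|\Phi_i(\phi_k)|^2\le m^{-2}\qquad\text{for all }N,M,k,
\end{equation}
which gives tightness in $H^{-s}$ for $s>1$.

\smallskip\noindent{\sc Step 5} (The bare coupling).
Starting from \eqref{e:window} and going backwards, \eqref{e:flow} gives $\rho_j\le C\log n_j$. So $\rho_j-\rho_{j+1}=b_N\log K+O(1)$ with an absolute constant, and
\[
\beta_{N,M}=\Big(b_N+O\Big(\frac1{\log K}\Big)\Big)\log\frac Mn+O(\log n).
\]
The left side does not depend on $K$ or $n$. Let $\min(N,M)\to\infty$, and then $K\to\infty$.\qed

\subsection{Proof of Theorem \ref{th:2}}

We work at $\beta=\beta_{N,M}$, so that \eqref{e:window} holds. Then $m^2G(0)=\fz_{j_*}^2\rho_e^{-1}(1+o(1))$, and $\|\Gamma_*\|_{\rm op}=n^2\gamma(0)\le Cn^2/\rho$.

Let $\cU$ be a small ball around $\Gamma_*$ for the norm $\|\cdot\|_*$, in the space of matrices with unit diagonal. Its radius depends only on $n$. By Lemma \ref{l:saddle} we can choose it so that on $\cU$
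\begin{equation}\label{e:hess}
\big|I''[X,X]-\|X\|_*^2\big|\le C\rho^{-1}\|X\|_*^2 .
\end{equation}
Put $F=S^*(f)\cdot S^*(g)$, which is linear in $\Gamma$, and $F_1=O(f)\cdot O(g)+\cR-F$. By \eqref{e:iter} and \eqref{e:conc}, it is enough to prove the statement for $\rho_e(F+F_1)$ under the density proportional to $e^{-N'I}$ on $\cU$. By \eqref{e:hess} and \cite{BL}, this density satisfies a Poincar\'e inequality for $\|\cdot\|_*$ with constant $C/N$.

\smallskip\noindent{\sc Step 1} (The term $F_1$ is negligible).
If $\cU$ is small enough, then by \eqref{e:gamma} and Step 2 of the previous proof, on $\cU$ we have
\[
|O(f)|+|S^*(f)|\le C\rho^{-1/2},\qquad|O(f)-S^*(f)|\le C\rho^{-1}.
\]
Lemma \ref{l:low} with $s=C\rho^{-1/2}$ gives
\[
|D_yO(f)|+|D_yS^*(f)|\le Cn^{-2},\qquad|D_y(O(f)-S^*(f))|\le C\rho^{-1/2}n^{-2}.
\]
The same bounds hold for $g$. Hence $\sum_y|D_yF_1|^2\le C\rho^{-2}n^{-2}$.

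Let $\Theta$ be the gradient of $F_1$ with respect to the entries of the Gram matrix. Then $\sum_y|D_yF_1|^2=4\tr(\Theta\Gamma\Theta)$. The squared norm of $dF_1$ dual to $\|\cdot\|_*$ is at most
\[
2\tr(\Theta\Gamma_*\Theta\Gamma_*)\le C\|\Gamma_*\|_{\rm op}\tr(\Theta\Gamma\Theta).
\]
Therefore $N\Var(\rho_eF_1)\le C/\rho=o(1)$.

\smallskip\noindent{\sc Step 2} (Gaussian fluctuations).
Write $F(\Gamma)-F(\Gamma_*)=\varsigma\,\langle X_0,\Gamma-\Gamma_*\rangle_*$, where $X_0$ has zero diagonal and $\|X_0\|_*=1$. Put
\[
\xi=\sqrt{N'}\,\langle X_0,\Gamma-\Gamma_*\rangle_*,\qquad \tilde\xi=\sqrt{N'}\,I'(\Gamma)[X_0].
\]
By \eqref{e:hess} and the Poincar\'e inequality, $\Var(\tilde\xi-\xi)\le C\rho^{-2}$.

Integration by parts gives $\E\,\tilde\xi\varphi(\xi)=\E\,\varphi'(\xi)$ for Lipschitz $\varphi$, up to a boundary term. That term is exponentially small in $N$, by \eqref{e:coer}. In particular $\E\tilde\xi=o(1)$. So the centered variable $\xi^\circ=\xi-\E\xi$ satisfies
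\[
|\E\,\xi^\circ\varphi(\xi^\circ)-\E\,\varphi'(\xi^\circ)|\le o(1)\big(|\varphi(0)|+\|\varphi'\|_\infty\big).
\]
Taking $\varphi(t)=t$ gives $\Var\xi=1+o(1)$. By Stein's lemma \cite{CGS}, the law of $\xi^\circ$ is within $o(1)$ of the standard Gaussian in Wasserstein distance.

\smallskip\noindent{\sc Step 3} (The variance).
The number $\varsigma^2$ is the variance of $F$ under the standard Gaussian law for $\|\cdot\|_*$ on matrices with zero diagonal. That law is obtained from the centered Gaussian symmetric matrix with covariance $\Gamma_*(x,z)\Gamma_*(y,w)+\Gamma_*(x,w)\Gamma_*(y,z)$, by conditioning its diagonal to vanish.

View $\Gamma_*$ as an integral kernel on $\T^2$, and put $w_n=(\Gamma_*f)(\Gamma_*g)$. Before conditioning, the diagonal has covariance $2\Gamma_*(x,y)^2$, and its covariance with $F$ is $2w_n(x)$. In terms of the discrete Fourier coefficients of $w_n$, this gives
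\[
\varsigma^2=\Gamma_*(f,f)\,\Gamma_*(g,g)+\Gamma_*(f,g)^2-2\sum_k\frac{|\widehat{w}_n(k)|^2}{(\gamma*\gamma)(k)} .
\]
Only a fixed finite set of $k$ contributes. By \eqref{e:gamma} and \eqref{e:window}, $\rho_e\gamma(k)=\widehat\cC(k)+o(1)$ and $\rho_e\gamma(k)\le C(1+|k|^2)^{-1}$. Dominated convergence in $\gamma*\gamma$ gives $\rho_e^2\varsigma^2=\Sigma(f,g)+o(1)$.\qed

\subsection{Proof of Corollary \ref{cor}}

Tightness follows from \eqref{e:tight}. Convergence follows from Theorem \ref{th:1}, by choosing $M=M(N)$ so large that the law of $\Phi$ is close to $\nu^N$.

Take $f=g=1$, so that $\E X(1,1)=m^{-2}$ on every lattice. The same diagonal argument and Theorem \ref{th:2} show that, under $\nu^N$, the variable $\sqrt N(X(1,1)-m^{-2})$ converges in law to a Gaussian with variance $\Sigma(1,1)<2m^{-4}$.

Suppose $\nu^N$ were Gaussian for infinitely many $N$. By $O(N)$ invariance, the variables $\Phi_i(1)$ would be independent and identically distributed, with variance tending to $m^{-2}$. The limiting variance would then be $2m^{-4}$, a contradiction.\qed

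\appendix
\section{Proof of Lemma \ref{l:gauss}}\label{s:app}

The inequalities for $L$ follow from (Q) and the Poincar\'e inequality on a block. For the rest we work on the infinite lattice, since the operators on the torus are the periodizations of the kernels computed there. Measure positions in units of blocks, with block centers in $\Z^2$, and put
\[
q(k)=K^2\widehat Q(k/K),\qquad u(k)=\prod_{i=1}^2\frac{\sin(k_i/2)}{K\sin(k_i/2K)} .
\]
For a block momentum $p$, sums over $k$ run over $p+2\pi\Z^2$ modulo $2\pi K$. Set
\[
\Sigma_p=\sum_{k\ne p}\frac{u(k)^2}{q(k)},\qquad E(p)=u(p)^2+q(p)(1+\Sigma_p).
\]
On nonconstant modes we have
\[
Q^0=(1+PQ^{-1}P^*)^{-1},\qquad\cA=Q^{-1}P^*Q^0,\qquad L^{-1}=Q^{-1}-Q^{-1}P^*Q^0PQ^{-1}.
\]
Hence $\widehat{Q^0}(p)=q(p)/E(p)$. With integrals over $[-\pi,\pi]^2$,
\begin{align*}
\cA_{xy'}&=\int\frac1{E(p)}\sum_k\frac{q(p)}{q(k)}u(k)e^{ik\cdot(x-y')}\frac{dp}{4\pi^2},\\
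L^{-1}_{xy}&=\int\Big[\sum_k\frac{e^{ik\cdot(x-y)}}{q(k)}-\frac{q(p)}{E(p)}\sum_{k,k'}\frac{u(k)u(k')}{q(k)q(k')}e^{ik\cdot x-ik'\cdot y}\Big]\frac{dp}{4\pi^2}.
\end{align*}
In the last bracket, the singular terms with $k=k'=p$ combine into $e^{ip\cdot(x-y)}(1+\Sigma_p)/E(p)$.

Let $p$ be complex, with $|\mathrm{Re}\,p_i|\le4$ and $|\mathrm{Im}\,p_i|\le1$. Then $|u(k)|\le C\prod_i(1+|k_i|)^{-1}$ with a numerical constant. Also $q(k)=\alpha\,k\cdot k+O(|k|^4/K^2)$, with $\alpha=1+O((Kn)^{-2})$. Suppose $K$ is large depending on $\kappa,a,A_1$. For $k\ne p$ with $|k|\le\sqrt K$, we get $|q(k)|\ge c|k|^2$ with a numerical constant. For $|k|>\sqrt K$ we have $q(k)=q(\mathrm{Re}\,k)+O(|k|)$, so $|q(k)|\ge a|k|^2/2$.

The part of $\sum_{k\ne p}|k||u(k)/q(k)|$ with $|k|>\sqrt K$ therefore tends to zero as $K\to\infty$. So this sum and $E(p)$ are bounded by numerical constants. For real $p\in[-\pi,\pi]^2$ we have $E(p)\ge u(p)^2\ge(2/\pi)^4$. By Cauchy's estimate, $|E|$ is bounded below on a strip of numerical width. All the integrands are periodic in $p$ and analytic in that strip. Shifting the contour gives the exponential bounds in (1)--(3), including the bound on the gradient of $\cA$. The lower bound on $\widehat{Q^0}$ follows from the upper bound on $E$. The identity $\cA1=1$ follows from $L1=P^*1$.

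For $x=y$, all terms in the formula for $L^{-1}$ are $O(1)$ except $\sum_{k\ne p}1/q(k)$. Hence
\[
L^{-1}_{xx}=\int_{[-\pi K,\pi K]^2\setminus[-\pi,\pi]^2}\frac{dk}{4\pi^2q(k)}+O(1)=\frac{\log K}{2\pi}+O(1).
\]
Periodization changes this by at most $C_Ke^{-cn}$.

Finally, $q(p_n)=|p_n|^2$ by (Q), and $1-|p_n|^2/12\le u(p_n)^2\le1$. So $1\le E(p_n)\le1+C|p_n|^2$, which is the last assertion of (1).\qed

\end{document}
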